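# Random triangulated 3-manifolds are not hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dunfield and Thurston asked whether a uniformly random triangulation of a closed oriented 3-manifold with $n$ tetrahedra is hyperbolic with probability tending to 1. We show that this probability is at most $n^{-cn}$. With high probability the manifold has $(\frac13+o(1))n$ summands $S^2\times S^1$ and simplicial volume $o(n)$. We also count these triangulations up to exponential factors: there are $n^{n/3}e^{O(n)}$ of them, of which $n^{n/10}e^{O(n)}$ are simplicial complexes.

## 1. Introduction

Let $\mathcal T_n$ be the set of isomorphism classes of triangulations of closed, connected, oriented 3-manifolds with $n$ tetrahedra. A triangulation is a collection of tetrahedra with faces glued in pairs. It need not be a simplicial complex.

Dunfield and Thurston [DT, §2.1] proposed the uniform measure on $\mathcal T_n$ as a model of a random 3-manifold. They asked whether the probability of being hyperbolic tends to 1, and noted that they did not know whether to expect irreducibility.

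### Previous results

- A random gluing of $n$ tetrahedra is a manifold with probability $o(1)$ [DT, Proposition 2.8].
- We have $|\mathcal T_n|=\exp(\Theta(n\log n))$; see [ADJ] and [Bu, Theorem 4]. These bounds do not determine the constant in the exponent.
- For *coloured* triangulations, Chapuy and Perarnau [CP] obtained the sharp count $n^{n/6}e^{O(n)}$ and showed that a typical one has $O(n/\log n)$ vertices. They remark that the uncoloured case seems more involved.
- Hyperbolicity is generic in other models: Heegaard splittings [Ma], gluings of truncated tetrahedra [PR], and Dehn surgeries [WZ].

To our knowledge, no asymptotic result on the topology of a uniform element of $\mathcal T_n$ was known.

### New results

Write $M=M'\,\#\,s(S^2\times S^1)$, where $M'$ has no summand $S^2\times S^1$. Let $\|M\|$ be the simplicial volume. Throughout, $c$ and $C$ are positive absolute constants, and $e^{O(n)}$ denotes a factor between $C^{-n}$ and $C^n$.

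**Theorem A.** *Let $n$ be large, let $T$ be uniform in $\mathcal T_n$, and let $M$ be its underlying manifold.*

1. *The probability that $s=0$ is at most $n^{-cn}$. Hence the same bound holds for the probability that $M$ is irreducible, and for the probability that $M$ is hyperbolic.*
2. *With probability at least $1-e^{-n}$, the triangulation has $O(n/\log n)$ vertices, and*
$$\left|s-\frac n3\right|+\operatorname{rank}\pi_1(M')+\|M\|=O\!\left(\frac n{\sqrt{\log n}}\right).$$

**Theorem B.** *We have $|\mathcal T_n|=n^{n/3}e^{O(n)}$. A random oriented gluing of $n$ tetrahedra is a manifold with probability $n^{-2n/3}e^{O(n)}$.*

**Theorem C.** *For large $n$, the number of simplicial complexes in $\mathcal T_n$ is $n^{n/10}e^{O(n)}$.*

In particular, there are at most $C^nn^{n/10}$ simplicial 3-spheres with $n$ tetrahedra. We do not settle whether there are only exponentially many; see [DP] for the status of that problem.

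### Method

We build on Benedetti's analysis [B] of *Mogami gluings*, which identify two boundary triangles that already share a vertex. He follows the boundary circles of the vertex links as they split and merge, and exploits the freedom to reorder the gluings. That such local gluings contribute only an exponential factor goes back to Durhuus–Jonsson [DJ] and Mogami; see also [BP].

We apply this bookkeeping to arbitrary gluing sequences. We give the vertices weights of total $4n$, so that each gluing that is expensive to describe uses up weight 3. We then move wasteful configurations to the front of the sequence and conclude that they are rare. Finally, we show that a triangulation with few wasteful configurations contains many independent 2-spheres.

## 2. Counting gluing sequences

Fix $n$ labelled oriented tetrahedra with labelled vertices. We call their $4n$ vertices *corners*. A *pairing* is an orientation-reversing affine identification of two distinct faces. It is determined by the two faces and the image of one corner.

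A *partial gluing* $X$ is a set of tetrahedra together with pairings that use each face at most once. Unused faces are *free*. The *vertices* and *edges* of $X$ are the resulting classes of corners and of edges. We write $|\alpha|$ for the number of corners in a vertex $\alpha$. The *dual graph* has a node for each tetrahedron and an edge for each pairing.

Each corner carries a small link triangle, and each pairing glues three pairs of sides of these triangles. The components of the resulting oriented surface are the vertex links. A complete gluing is a manifold if and only if all its links are spheres. If such a manifold has $V$ vertices and $E$ edges, then Euler's formula gives
$$E=n+V. \tag{1}$$

Let $\mathcal M_n$ be the set of complete gluings of our labelled tetrahedra that are manifolds, connected or not. An automorphism of a connected gluing is determined by its action on one tetrahedron. So each class in $\mathcal T_n$ has between $12^nn!/(12n)$ and $12^nn!$ representatives in $\mathcal M_n$.

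### 2.1. Merging and splitting

Suppose that the parts of a partition of the corners are merged over time. Consider all parts that ever occur and have size in $[2^i,2^{i+1})$. The maximal ones are disjoint, and those inside a given maximal one are nested. They therefore form at most $4n/2^i$ *chains*.

Thus, if we charge parts so that each chain receives at most $k$ charges, then
$$\sum_{\text{charges}}\log_2|\alpha|\le\sum_{i\ge0}(i+1)\frac{4kn}{2^i}=16kn. \tag{2}$$
A part that merges with a part at least as large is the last member of its chain.

Now extend a partial gluing to some $T\in\mathcal M_n$, gluing one pair of link sides at a time. Joining different boundary circles of one link would create genus, which later gluings cannot remove. So each operation is of one of two kinds.

- A *merge* joins circles of different links, of lengths $\ell_1\le\ell_2$, into a circle of length $\ell_1+\ell_2-2$.
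- A *split* turns a circle of length $\ell_1+\ell_2+2$ into circles of lengths $\ell_1\le\ell_2$. Its *cost* is $\ell_1+1$.

Circles of length zero disappear.

**Lemma 1.** *The product of the costs of all splits is at most $C^n$.*

*Proof.* Let $\Pi=\sum\log(\ell+1)$, summed over the boundary circles. It starts nonnegative and ends at zero. A split increases $\Pi$ by at least $\log(\ell_1+1)-\log3$. A merge decreases it by at most $\log(2(\ell_1+1))\le\log(8|\alpha|)$, where $\alpha$ is the smaller of the two vertices. By (2), the merges decrease $\Pi$ by $O(n)$ in total. There are at most $6n$ splits, so the claim follows. ∎

### 2.2. Weights

For a vertex $\alpha$ of $X$, let $m(\alpha)\in\{0,1,2,3\}$ be the largest number of corners of $\alpha$ on a single free face, with value 0 if no free face meets $\alpha$. Put
$$w(X)=\sum_\alpha m(\alpha).$$

Fix a partial gluing $X$ of all $n$ tetrahedra. Fix also a *rule* that selects a free face of every incomplete gluing. Given $T\in\mathcal M_n$ containing $X$, we build $T$ in steps. At each step the rule selects a face $F$, and we add the pairing of $F$ with its partner $F'$ in $T$.

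We maintain weights $\mu(\alpha)$, initially equal to $m(\alpha)$. At each step, divide the vertices meeting $F$ or $F'$ into *groups*, according to the new vertex $\omega$ that will contain them. Set
$$\mu(\omega)=\max\Big(m(\omega),\ \max_{\alpha\text{ in the group}}\mu(\alpha)\Big).$$
Other weights are unchanged. We always have $m\le\mu\le3$. The total weight never increases, since $m(\omega)$ is at most the sum of $m$ over the group.

Choose a largest vertex in each group as its *leader*. Charge every non-leader. Charge the leader $\alpha$ too if $\mu(\omega)>\mu(\alpha)$. Weights are nondecreasing along a chain, so each chain receives at most three charges to leaders and one to a non-leader. Hence (2) applies with $k=4$.

We distinguish three kinds of step.

- A step is *Mogami* if it identifies two corners that already belong to the same vertex.
- A non-Mogami step is *near* if some charged vertex $\alpha$ meeting $F$ and some charged vertex $\beta$ meeting $F'$ have corners in a common tetrahedron. We allow $\alpha=\beta$.
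- All other steps are *far*.

**Lemma 2.** *For fixed $X$ and a fixed rule, at most $C^nn^k$ elements of $\mathcal M_n$ are built with at most $k$ far steps.*

*Proof.* We record the kind of each step, and describe its pairing in terms of the current partial gluing.

A far step has at most $12n$ possibilities.

In a Mogami step, first glue a pair of sides lying in the same link. This is a split. The pairing is determined by a corner of $F$, a direction along the boundary circle, and the cost of the split.

In a near step, we specify in order:

1. a corner of $F$, which identifies $\alpha$;
2. a corner of $\alpha$ in the common tetrahedron;
3. a corner of that tetrahedron, which identifies $\beta$;
4. a corner of $\beta$ on $F'$, followed by the face $F'$ and the pairing.

This takes one integer at most $|\alpha|$, one integer at most $|\beta|$, and a bounded amount of other data.

In total we record at most $4n$ positive integers for the Mogami and near steps. By Lemma 1 and (2), their product is at most $C^n$. The number of sequences of $j$ positive integers with product at most $P$ is at most $P^2(\sum_{i\ge1}i^{-2})^j$. The lemma follows. ∎

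**Lemma 3.** *A far step decreases the total weight by at least 3.*

*Proof.* Suppose that a group contains $j$ of the three identified pairs of corners. We show that it loses weight at least $j$. Since the step is not near, no charged vertex meets both $F$ and $F'$.

Suppose first that the leader is not charged. The loss is then the total weight of the non-leaders. Since the step is not Mogami, each of the $j$ pairs involves a non-leader. A non-leader $\beta$ meets only one of the two faces, so it is involved in at most $m(\beta)\le\mu(\beta)$ pairs. The loss is therefore at least $j$.

Suppose now that the leader is charged. The group then divides into the vertices meeting $F$ and those meeting $F'$, with total weights $L,L'\ge j$. No tetrahedron has corners from both families. Hence $\mu(\omega)\le\max(L,L')$, and the loss is at least $\min(L,L')\ge j$. ∎

**Corollary 4.** *At most $C^nn^{w(X)/3}$ elements of $\mathcal M_n$ contain $X$. At most $C^nn^{(4n-h)/3}$ elements of $\mathcal M_n$ have at least $h$ vertices.*

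*Proof.* The first claim follows from Lemmas 2 and 3. For the second, start with no pairings. The total weight is initially $4n$, and every final vertex has $\mu\ge1$. ∎

## 3. Proof of Theorem B

Corollary 4 gives $|\mathcal M_n|\le C^nn^{4n/3}$, and hence $|\mathcal T_n|\le C^nn^{n/3}$.

For the lower bound, take tetrahedra $t_i=a_ia_i'b_ic_i$ for $i\in\mathbb Z/n$, with pairings
$$a_ib_ic_i\leftrightarrow a_i'b_ic_i,\qquad a_ia_i'c_i\leftrightarrow a_{i+1}a_{i+1}'b_{i+1}.$$
Both are given by transpositions of the corner names, so they reverse orientation. There are $n$ vertices $v_i=\{c_i,b_{i+1}\}$, one further vertex $u$, and $2n+1$ edges. The Euler characteristic is zero. It also equals the sum of the genera of the links, so this gluing is a manifold.

Let $k=\lfloor n/3\rfloor$, and let $\sigma$ be a permutation of $\{1,\dots,k\}$. For each $j$, put $i=3j-1$ and $l=3\sigma(j)$. Remove the self-pairing of $t_i$ and the pairing between $t_l$ and $t_{l+1}$. In their place, pair

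- $a_ib_ic_i$ with $a_{l+1}a'_{l+1}b_{l+1}$, sending $a_i$ to $b_{l+1}$;
- $a'_ib_ic_i$ with $a_la'_lc_l$, sending $a'_i$ to $c_l$.

Call the result $T_\sigma$. It is connected, because $t_l$ and $t_{l+1}$ are now joined through $t_i$.

On the links, this performs $3k$ *switches*, in each of which two glued pairs of sides exchange partners. Each switch involves one pair from the link of $u$ and one from the link of some $v_p$. Each of $v_1,\dots,v_{3k}$ is used exactly once. So if we perform the switches one at a time, each involves two different components.

A switch between two different spheres produces only spheres. Indeed, cutting a sphere along one edge gives either a disc with two sides or two discs with one side each. Regluing gives two spheres if both cuts are of the second type, and one sphere otherwise. Thus $T_\sigma$ is a manifold.

Given the isomorphism class of $T_\sigma$, specify the corner names $a,a',b,c$, the set of tetrahedra $t_{3j-1}$, and the tetrahedron $t_1$. There are at most $C^n$ choices. We can then undo the switches, recover all indices, and read off $\sigma$. Hence $|\mathcal T_n|\ge k!/C^n$, as required.

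Finally, there are $(4n-1)!!\,3^{2n}=n^{2n}e^{O(n)}$ complete gluings, which gives the stated probability. ∎

## 4. Defects are rare

A *defect* is a connected partial gluing $Y$ with $t$ tetrahedra and at most $t+3$ pairings, such that $w(Y)\le t+2$. Let $q(T)$ be the largest number of defects contained in $T$ that have pairwise disjoint sets of tetrahedra.

**Proposition 5.** *For uniform $T\in\mathcal T_n$ with $V$ vertices, and any integer $h\ge1$,*
$$\Pr\big(q(T)\ge h\text{ or }V\ge h\big)\le C^nn^{-h/3}.$$

*Proof.* We glue the defects first. Consider the partial gluings $X$ consisting of $h$ disjoint defects, on $t$ tetrahedra in total, and $n-t$ unglued tetrahedra.

There are at most $C^nn^{t-h}$ of these. To specify one, choose a root in each defect, in at most $2^n$ ways. Next grow a spanning tree of each defect, paying a factor $O(n)$ for each non-root tetrahedron. Finally add at most four more pairings inside each defect. For a defect with $t_i$ tetrahedra this can be done in at most $C^{t_i}$ ways.

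Each such $X$ has $w(X)\le4(n-t)+t+2h$. By Corollary 4, the number of elements of $\mathcal M_n$ containing one is at most
$$C^n\,n^{t-h}\,n^{(4n-3t+2h)/3}=C^nn^{(4n-h)/3}.$$
Sum over $t$ and add the vertex bound of Corollary 4. Then pass to isomorphism classes and divide by the lower bound of Theorem B. ∎

The rest of the argument is deterministic.

**Theorem 6.** *Let $T\in\mathcal T_n$ have $V$ vertices, and put $\delta=\sqrt{n(q(T)+1)}+V$. Then*
$$|s-n/3|+\operatorname{rank}\pi_1(M')+\|M\|=O(\delta).$$

*Proof of Theorem A from Theorem 6.* If $s=0$ and $n$ is large, then $q(T)\ge cn$ or $V\ge cn$. So Proposition 5 gives part 1. For part 2, apply it with $h=\lceil Kn/\log n\rceil$ for a large constant $K$. ∎

## 5. Proof of Theorem 6

Write $q=q(T)$ and $R=\max(6,\lceil\sqrt{n/(q+1)}\,\rceil)$. Choose a maximal family of disjoint defects having at most $R$ tetrahedra each, and let $Z$ be the set of their tetrahedra. Then $|Z|\le Rq$, so
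$$|Z|+n/R=O(\delta).$$
No defect with at most $R$ tetrahedra avoids $Z$.

Call a cycle of the dual graph *short* if it has length at most $R$ and avoids $Z$. Loops and pairs of parallel edges count as cycles. We identify subgraphs of the dual graph with partial gluings.

We use the following test. Let $Y$ be connected, with $t$ tetrahedra and at most $t+3$ pairings. The pairings in a spanning tree produce a simplicial ball with $t+3$ vertices. Each vertex $\alpha$ of $Y$ is a union of some number $\nu(\alpha)$ of vertices of this ball, and $m(\alpha)\le\nu(\alpha)$. Hence
$$Y\text{ is a defect}\iff m(\alpha)<\nu(\alpha)\text{ for some }\alpha. \tag{3}$$
In particular, $Y$ is a defect if some $\nu(\alpha)\ge4$.

### 5.1. Short cycles

For $k=1,2,3$, define $P_k$ as follows. Take the first $k$ of the tetrahedra
$$abca',\qquad a'bcb',\qquad a'b'cc',$$
glued along their common faces. Pair the last triangle ($a'bc$, $a'b'c$ or $a'b'c'$, respectively) with $abc$ by erasing primes.

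Each tetrahedron has one *vertical* edge: $aa'$, $bb'$ or $cc'$. It joins the corners opposite the two paired faces. No other edge of the tetrahedron has both ends in the same vertex of $P_k$.

**Lemma 7.** *Every short cycle is a copy of $P_1$, $P_2$ or $P_3$.*

*Proof.* Let the cycle have length $k$, and orient it. Each tetrahedron has an entry face and an exit face. Two corners lie on both, one only on the entry face, and one only on the exit face. Following the identifications, each vertex is therefore a *strand* of corners, which is either a path or a circuit. Exactly $k$ strands are paths, one starting in each tetrahedron.

Let $c_\alpha(\Delta)$ be the number of times the strand $\alpha$ crosses the glued triangle $\Delta$. For the spanning tree that omits $\Delta$, we have $\nu(\alpha)=c_\alpha(\Delta)+1$ for a path and $\nu(\alpha)=c_\alpha(\Delta)$ for a circuit.

The cycle is not a defect, so $\nu(\alpha)=m(\alpha)$ for every choice of $\Delta$. Thus $c_\alpha(\Delta)$ is a positive integer $c_\alpha$ independent of $\Delta$. Since $\sum c_\alpha=3$, we get $k\le3$. It also follows that each path ends in the tetrahedron where it starts.

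In each tetrahedron, map the entry face to the exit face, fixing their common edge. Composing these maps with the pairings gives a permutation of the corners of $\Delta$ with cycle lengths $c_\alpha$. All $2k$ maps reverse orientation, so this permutation is even. If it were a 3-cycle, there would be just one strand, a path with $\nu=4$. So it is the identity.

There are therefore three strands, each crossing every glued triangle once. Each tetrahedron replaces the corner on a different strand. This is $P_k$. ∎

Let $P_0$ be a single unglued tetrahedron. Let $Q$ be obtained from $P_2$ by attaching a tetrahedron $aa'ba''$ along $aa'b$ and pairing $a''a'b$ with $aa'c$, in that order. Thus $Q$ consists of two copies of $P_2$ sharing one tetrahedron. Its vertices are $\{a,a',a''\}$ and $\{b,b',c\}$.

Consider the graph formed by all tetrahedra outside $Z$ and all edges of short cycles. Call its components *blocks*.

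**Lemma 8.** *Every block is a copy of $P_0,P_1,P_2,P_3$ or $Q$.*

*Proof.* Suppose that two distinct short cycles share at least two tetrahedra. Their union has at most four nodes and contains a theta graph. All cycles of this theta graph are short. By Lemma 7, it is a triple edge or a triangle with one doubled edge.

At a node of degree three, the vertical edges of the three cycles are the three sides of the remaining free face. So all corners of that face lie in one vertex.

- For a triple edge, the two free faces are distinct triples among the five vertices of the ball. They overlap, giving $\nu\ge4$.
- For a triangle with a doubled edge, take the spanning tree inside the triangle. Our vertex is a union of vertices of $P_3$, each having $\nu=2$. Since it has $\nu\ge3$, it has $\nu\ge4$.

Both cases give a defect, so neither occurs.

Next suppose that short cycles $Y$ and $Y'$ share exactly one tetrahedron $\tau$. They use complementary pairs of its faces. Their vertical edges in $\tau$ are therefore opposite edges, say $aa'$ for $Y$ and $bc$ for $Y'$.

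Let $Y'=P_k$. The corners $a,a'$ lie on the two strands of $Y'$ that do not contain $b,c$, and $k-1$ of these strands are paths. So the vertex of $Y\cup Y'$ containing $a,a'$ has $\nu=k+1$. If $k=3$, this gives a defect. If $k=1$, no free face has two corners in that vertex, which again gives a defect.

Thus $Y'=P_2$, and by symmetry $Y=P_2$. The only remaining choices are which of $b,c$ lies on the circuit of $Y$, and which of $a,a'$ lies on the circuit of $Y'$. Up to renaming, the union is $Q$.

Finally, suppose that a block contains three short cycles. Then it contains a chain of three copies of $P_2$. The outer two are disjoint, since otherwise a 3-cycle would share two nodes with the middle one. The chain is thus $Q$ with another $P_2$ attached at $a'bcb'$. One of $b,b'$ lies on a path of this new cycle. This raises $\nu$ of the vertex $\{b,b',c\}$ to 4, giving a defect. ∎

### 5.2. Ports

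Call the free faces of a block its *ports*. Call the pairings of $T$ that lie in no block *joints*. No joint has both ends in one block, since it would then lie on a short cycle.

The edge $bc$ of $P_1$ meets no port. Every other edge of a block occurs exactly twice as a side of a port. These edges define the cubic *port graph* of the block, whose nodes are the ports. Direct inspection gives the following.

| Block | Port graph |
|---|---|
| $P_0$ | $K_4$ |
| $P_1$ | An edge joining $aa'b$ and $aa'c$, with a loop at each end |
| $P_2$ | The path $aa'c,\ aa'b,\ a'bb',\ bb'c$, with its middle edge doubled and a loop at each end |
| $Q$ | The path $aa'a'',\ aa''b,\ a'bb',\ bb'c$, with its middle edge doubled and a loop at each end |
| $P_3$ | A hexagon with alternate edges doubled; the single edges are the vertical edges |

A port carrying a loop is a *cone port*. Two of its sides are identified, fixing their common corner, the *apex*. The third side is its *base*. The two apexes of $P_1$ are distinct vertices of the block, and the two apexes of $P_2$ are the same vertex. In both blocks these vertices meet no other ports.

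**Lemma 9.** *If a joint pairs two cone ports, then it matches their apexes, and neither block is $Q$.*

*Proof.* In each block, the vertices meeting a given cone port have total $\nu$ equal to 3. Together they have at most two corners on any other port.

Suppose that the apexes are not matched, or that one block is $Q$. In the union of the two blocks along the joint, all these vertices then merge into one. It has $\nu=3$ and $m\le2$. The union has $t\le6$ tetrahedra and at most $t+3$ pairings, so it is a defect. This is impossible. ∎

### 5.3. Counting edges

Call an edge of $T$ *good* if it has degree at most $R$ and lies in no tetrahedron of $Z$. Call it *bad* otherwise. The degrees sum to $6n$, so there are at most $6n/R+6|Z|=O(\delta)$ bad edges.

Going around a good edge $e$ traces a closed walk in the dual graph. Every cycle in the subgraph it traces is short. So every joint on the walk is a bridge of that subgraph, and is crossed an even number of times. Therefore
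$$\text{a good edge occupies either 0 or 2 sides of each joint.} \tag{4}$$

Consequently a good edge is either the interior edge of a $P_1$, or a disjoint union of cycles in port graphs. Call these cycles *curves*. By (4), distinct curves use disjoint sets of ports, even if they belong to different good edges. A curve is *long* if it is not a loop.

Let $p_0,p_1,p_2,p_3,p_Q$ be the numbers of blocks of each type. By the table, the number $\lambda$ of long curves is at most
$$\Lambda=p_0+p_2+3p_3+p_Q.$$
Let $y\le\lambda$ be the number of good edges containing a long curve. Let $x$ be the number of joints between two cone ports. A good edge made only of loops consists of the two loops at one such joint. Hence
$$E\le p_1+x+y+O(\delta). \tag{5}$$

To estimate $x$, form a graph $\Gamma$ on the cone ports of all blocks $P_1$ and $P_2$. Its edges are the $x$ joints, together with one *internal* edge joining the two cone ports of each $P_2$. Each component is an alternating path, possibly a single node, or an alternating cycle.

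Define the *excess* of a component as its number of joints minus its number of internal edges. It lies in $\{-1,0,1\}$. Let $k_\pm$ count the components of excess $\pm1$.

A component of excess $1$ is a path with a $P_1$ port at both ends. By Lemma 9, its apexes form an entire vertex of $T$. So $k_+\le V$, and
$$x=p_2+k_+-k_-=p_2-k_-+O(\delta). \tag{6}$$

Counting tetrahedra gives $n\ge p_1+p_2+\Lambda+2p_Q$. Also $E\ge n$ by (1). Combining these facts with (5) and (6), we obtain
$$2p_Q+k_-+(\Lambda-\lambda)+(\lambda-y)=O(\delta). \tag{7}$$
All four terms are nonnegative.

Call a long curve *solitary* if it is the only long curve of its edge. At most $2(\lambda-y)$ long curves are not solitary. So there are $\Lambda-O(\delta)$ solitary curves.

A port on a solitary curve is paired with a port on another curve of the same edge, which must be a loop. Thus **every port on a solitary curve is paired with a cone port**, and its two sides on the curve are matched with the sides through the apex.

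A long curve in $P_0$ has length 3 or 4. We claim that only $O(\delta)$ solitary curves have length 3 in a $P_0$. Such a curve consists of the three edges at a corner $o$. The three faces at $o$ are paired with cone ports, with $o$ matched to each apex.

By (7), we may discard the cases in which one of these cone ports belongs to a $Q$ or to a component of excess $-1$. In the remaining cases, each port starts a path of excess 0 in $\Gamma$, which ends at a $P_1$ port. Then $o$ and the apexes along these three paths form an entire vertex of $T$. This vertex has no other corner in a block $P_0$. So at most $V$ cases remain, which proves the claim.

Call a block *regular* if it is one of the following:

- a $P_1$;
- a $P_0$ with a solitary curve of length 4;
- a $P_2$ with a solitary curve;
- a $P_3$ with three solitary curves, which are necessarily its three double edges.

We have shown that all but $O(\delta)$ blocks are regular. Every port of a regular block is a cone port or is paired with one.

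Counting the cone ports by the type of their partner now gives
$$2p_1+2p_2=2x+4p_0+2p_2+6p_3+O(\delta).$$
By (6) and (7), $x=p_2+O(\delta)$. Hence $p_1=2p_0+p_2+3p_3+O(\delta)$. Since $n=p_0+p_1+2p_2+3p_3+O(\delta)$, it follows that
$$p_1+p_2+p_3=\tfrac23n+O(\delta).$$

Contract each block of the dual graph to a point. Let $\kappa$ be the number of nodes of the resulting graph, and $J$ the number of joints. Its cycle rank is
$$r=J-\kappa+1=n+1-p_1-p_2-p_3-2p_Q=\tfrac13n+O(\delta). \tag{8}$$

### 5.4. Topology

Let $\mathcal C$ be the set of triangles of $T$ that come from cone ports. We have $|\mathcal C|=J-O(\delta)$. Each such triangle is a singular disc bounded by its base. (The use of cone faces as discs is familiar from [JR].)

The base of such a triangle occupies either one or three of its sides. By (4), it is a bad edge. So there are only $O(\delta)$ different bases.

**Lower bound on $s$.** Two of these discs with the same base give a map $S^2\to M$. The resulting cycles span a space of rational cellular 2-cycles of dimension at least $|\mathcal C|-O(\delta)$.

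A 3-chain whose boundary is supported on $\mathcal C$ has constant coefficient on each block. The fundamental cycle has boundary zero. Hence the boundaries supported on $\mathcal C$ form a space of dimension at most $\kappa-1$. The image of $\pi_2(M)$ therefore spans a subspace of $H_2(M;\mathbb Q)$ of dimension at least $r-O(\delta)$.

The maps collapsing $M$ onto its prime summands $M_i$ give an isomorphism $H_2(M)\cong\bigoplus H_2(M_i)$. By the sphere theorem, $\pi_2(M_i)=0$ unless $M_i=S^2\times S^1$. So this subspace has dimension at most $s$, and
$$s\ge r-O(\delta). \tag{9}$$

**The fundamental group.** The dual cycle of a regular block $P_1$, $P_2$ or $P_3$ is freely homotopic to the loop $aa'$. This loop is the base of a triangle in $\mathcal C$, so it is null-homotopic. The fundamental group of the dual graph surjects onto $\pi_1(M)$. Therefore $\pi_1(M)$ has rank at most $r+O(\delta)$. By Grushko's theorem,
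$$s+\operatorname{rank}\pi_1(M')\le r+O(\delta).$$
Together with (8) and (9), this gives the required bounds on $s$ and on $\operatorname{rank}\pi_1(M')$.

**Simplicial volume.** Put $\pi=\pi_1(M)$. By Gromov's mapping theorem [G], $\|M\|$ is the $\ell^1$-seminorm of the image of $[M]$ in $H_3(\pi;\mathbb R)$.

Choose an equivariant map from the vertices of the universal cover of $T$ to $\pi$. Each tetrahedron gives a 4-tuple in $\pi$, defined up to translation. The sum of the normalized alternations of these tuples represents the image of $[M]$ in the homogeneous bar complex.

Each tetrahedron contributes norm at most 1. One with a null-homotopic loop edge has a repeated entry, and contributes zero. Every tetrahedron of a regular block has a face in $\mathcal C$, and hence has such an edge. Therefore $\|M\|=O(\delta)$. This proves Theorem 6, and with it Theorem A. ∎

## 6. Proof of Theorem C

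### Upper bound

We reorder the gluings using a random order of the vertices, an averaging related to the $\mu$-vector of Bagchi and Datta [BD]. We need the following result.

**Theorem** (Burton–Datta–Singh–Spreer [BDSS, Theorem 1.1]). *Take a simplicial 2-sphere with $d$ vertices. Choose $i$ uniformly from $\{0,\dots,d\}$, and then a uniform set of $i$ vertices. The expected number of components of the induced graph is at most $1+(d-8)/20$.*

Let $T\in\mathcal T_n$ be simplicial. Each vertex lies in at least four tetrahedra, and each tetrahedron has four vertices. By Hall's theorem, we can mark one corner at each vertex so that the marks lie in distinct tetrahedra. Label the tetrahedra uniformly at random. The labels of the marked tetrahedra then order the vertices uniformly.

Start with no pairings, and use the following rule. Find the first marked corner whose current link has boundary, and select the first free face meeting that vertex. This completes the vertex links one after another.

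When the turn of a vertex $v$ begins, the glued triangles are exactly those containing an earlier vertex. Let $H_v$ be the plane graph induced in the link of $v$ by the later vertices. The current pieces of that link correspond to the regions of $H_v$.

Each non-Mogami step during this turn joins two pieces. The number of such steps is therefore at most the cycle rank of $H_v$. If $v$ has $d$ neighbours, the expectation of this rank is at most
$$\frac{3d-6}{3}-\frac d2+1+\frac{d-8}{20}=\frac{11d}{20}-\frac75.$$
By (1), the numbers $d$ sum to $2(n+V)$. So the expected number of far steps is at most $(11n-3V)/10$.

By Markov's inequality, a proportion at least $c/n$ of the labellings give at most $11n/10+1$ far steps. There are at most $2^{4n}$ sets of marks, and each determines a rule. Applying Lemma 2 and dividing by the number of labellings gives the bound $C^nn^{n/10}$.

### Lower bound

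We use handle additions to stacked spheres, as in Walkup [W]. Let $S$ be the boundary of the union of the 4-simplices $12345$, $23456$, $34567$ and $45678$. It is a 3-sphere with 14 tetrahedra. Each vertex lies in exactly two of
$$F_1=1234,\quad F_2=1235,\quad F_3=4678,\quad F_4=5678.$$
The other ten tetrahedra form a connected subgraph of the dual graph.

Choose four independent uniform perfect matchings, coloured $1,\dots,4$, between two sets of $N$ nodes. Put $\ell=\lfloor\frac18\log_2N\rfloor$. The expected number of cycles of length at most $2\ell$ is $O(16^\ell)=O(\sqrt N)$. So at least half of the $(N!)^4$ choices have $O(\sqrt N)$ such cycles.

For each of these choices, delete $O(N/\log N)$ edges to obtain a graph $H$ with two properties:

- its girth exceeds $2\ell$;
- every component spanned by two colours is a path with at most $\ell$ edges.

The deleted edges can be restored in at most $C^N$ ways. We therefore obtain at least $(N!)^2C^{-N}$ non-isomorphic coloured graphs $H$. Each has $O(N/\log N)$ components, because any original component with at most $2\ell$ nodes contains a cycle of length at most $2\ell$.

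Place a copy of $S$ at each node, with opposite orientations on the two sides of the bipartition. For each edge of colour $i$, identify the two copies of $F_i$ and remove its interior. Each vertex of the result corresponds to a label in $\{1,\dots,8\}$ and a two-coloured path. Its link is a connected sum of spheres along that path. So the result is a closed oriented manifold with $20N+O(N/\log N)$ tetrahedra.

It is also a simplicial complex. Suppose that faces in the copies at two different nodes have the same vertices. Each of these vertices supplies a path of length at most $\ell$ between the nodes. By the girth condition, all these paths coincide. The two faces are therefore identified along this path.

We can recover $H$ from the result and $O(N)$ bits. Record the vertex labels and mark the triangles that separate different copies. This identifies the copies. The edges of colours $1,2,3,4$ are then read from the triangles labelled $124$, $125$, $468$ and $568$.

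Finally, take $N=n/20-\Theta(n/\log n)$, small enough to leave room for padding. Join the components by connected sums. Reach exactly $n$ tetrahedra by further connected sums with $\partial\Delta^4$ and $\partial\Delta^2*\partial\Delta^2$, which add 3 and 7 tetrahedra respectively. There are $O(n/\log n)$ of these sums. Each can be undone by naming four vertices, so they lose only a factor $C^n$ in the count.

We obtain at least $(N!)^2C^{-n}=n^{n/10}e^{O(n)}$ simplicial elements of $\mathcal T_n$. ∎
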